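\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\T{\mathcal{T}}
\def\ML{\mathcal{ML}}
\def\GH{\mathcal{GH}}
\def\cX{\mathcal{X}}
\def\cD{\mathcal{D}}
\def\cH{\mathcal{H}}
\def\AdS{\mathrm{AdS}}
\def\II{\mathrm{I\hskip-1pt I}}
\def\so{\mathfrak{so}}
\def\tr{\mathrm{tr}}
\def\epsilon{\varepsilon}
\def\phi{\varphi}
\def\la{\langle}
\def\ra{\rangle}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{remq}{Remark}

\begin{document}

\title{Mess's mixed problem and isotropic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mess asked whether a globally hyperbolic anti-de Sitter $3$-manifold can be
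prescribed by the induced metric $m$ on one side of its convex core and the
bending lamination $\lambda$ on the other side. We show that this is possible
exactly when $\iota(\lambda,\nu)<\ell_m(\nu)$ for every nonzero measured
lamination $\nu$, and that the manifold is then unique. The proof regards
infinitesimal bendings as totally isotropic surfaces in the quadric of
signature $(4,4)$. Their Gauss maps produce a monotone family of Lagrangian
subspaces tangent to the moduli space.
\end{abstract}

\section{Introduction}

Mess's memoir of 1990 on Lorentz spacetimes of constant curvature \cite{Mess}
attaches four invariants to an anti-de Sitter spacetime, in the following way
(see also \cite{Notes,BSe}).

Fix a closed oriented surface $S$ of genus at least $2$, with Teichm\"uller
space $\T$ and space of measured laminations $\ML$. Let $\GH$ be the space of
marked, time-oriented, maximal globally hyperbolic anti-de Sitter structures
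on $S\times\R$. Every $M\in\GH$ has a compact convex core. The future and past
boundaries of the core are hyperbolic surfaces $m_+,m_-\in\T$, bent along
laminations $\lambda_+,\lambda_-\in\ML$.

Mess asked whether one can prescribe $M$ by the two metrics, by the two
laminations, or by the metric on one side and the lamination on the other
\cite{Notes}. For two metrics, existence is due to Diallo
\cite[Appendix]{BDMS}. For two laminations, existence is due to Bonsante and
Schlenker \cite{BS}, and uniqueness was recently proved by Prosanov, Schlenker
and Smith \cite{PSS}. In the parallel theory of quasifuchsian manifolds, Dular
and Schlenker have settled uniqueness in the first two problems
\cite{DS1,DS2}, and Mesbah has proved existence in the third \cite{Mesbah}.

To our knowledge the third, mixed, problem has remained open for anti-de
Sitter spacetimes. We solve it here. Write $\ell_m$ for hyperbolic length and
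$\iota$ for the intersection number.

\begin{thm}\label{th:mixed}
Let $m\in\T$ and $\lambda\in\ML$. There is a spacetime $M\in\GH$ with $m_+=m$
and $\lambda_-=\lambda$ if and only if
\begin{equation}\label{eq:dom}
\iota(\lambda,\nu)<\ell_m(\nu)\qquad\text{for all }\nu\in\ML\setminus\{0\}.
\end{equation}
This spacetime is unique, and it depends continuously on $(m,\lambda)$.
\end{thm}

This is the extreme case of a more general statement. The future of the core
is foliated by convex surfaces $\Sigma_\sigma$, $0<\sigma<\pi$, of constant
curvature $-1/\cos^2(\sigma/2)$. Let $\ell_\sigma$ be the length function of
$\Sigma_\sigma$ on $\ML$, and put
$$\ell_0=\ell_{m_+},\qquad \ell_\pi=\iota(\lambda_-,\cdot).$$
Then $\ell_\sigma$ belongs to the space
$\cX_\sigma=\{\cos(\sigma/2)\,\ell_h\mid h\in\T\}\simeq\T$ if $\sigma<\pi$,
and to $\cX_\pi=\{\iota(\lambda,\cdot)\mid\lambda\in\ML\}\simeq\ML$ if
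$\sigma=\pi$.

\begin{thm}\label{th:slab}
For $0\le\sigma<\sigma'\le\pi$, the map $M\mapsto(\ell_\sigma,\ell_{\sigma'})$
is a homeomorphism from $\GH$ onto
$$\cD_{\sigma,\sigma'}=\{(\ell,\ell')\in\cX_\sigma\times\cX_{\sigma'}\mid
\ell'<\ell\text{ on }\ML\setminus\{0\}\}.$$
\end{thm}

The notation $\ell_\pi$ shows how the mixed problem differs from the other
two. The lamination $\lambda_-$ is a degenerate induced metric on the future
boundary of $M$. Both data are therefore carried by surfaces that are convex
\emph{towards the same side}. These bound no convex body, so the usual
rigidity arguments do not apply to them directly.

Our tool comes from S\'evennec's account of Darboux's twelve surfaces
\cite{Sev}. He views an infinitesimal bending as a totally isotropic surface
$\phi$ in the projective quadric of signature $(4,4)$, and studies its Gauss
maps $\phi_\pm$ into the two quadrics related to it by triality. We use two
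features of this picture: $\phi_+$ is again totally isotropic, and its
derivative is a quadratic form apolar to the second fundamental form of the
surface. By the first, the bendings of $\Sigma_\sigma$ define a Lagrangian
subspace $L_\sigma$ of $T_M\GH$. By the second, $L_\sigma$ turns in a fixed
direction as $\sigma$ grows. The spaces $L_\sigma$ are then cyclically
ordered, and the order keeps the two ends $\sigma\to0$ and $\sigma\to\pi$
uniformly apart.

Sections \ref{sec:core} and \ref{sec:K} collect known facts on convex cores
and on the surfaces $\Sigma_\sigma$. The Gauss map is introduced in section
\ref{sec:gauss}, and used in section \ref{sec:opp} to compare two surfaces of
opposite convexity. We compute the motion of $L_\sigma$ in section
\ref{sec:lag} and deduce the cyclic order in section \ref{sec:order}. Section
\ref{sec:degen} treats the degenerations at $\sigma=0$ and $\sigma=\pi$, and
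section \ref{sec:end} proves the theorems.

Theorem \ref{th:mixed} suggests the same question for convex hulls of
quasicircles with no group acting, the setting of \cite{BDMS}. We leave it
open, since our argument uses the finite dimension of $\GH$.

\section{Convex cores}\label{sec:core}

Let $\Gamma=\pi_1(S)$ and $N=\dim\T=\dim\ML$. Let $V=\R^{2,2}$ and
$\AdS=\{x\in V\mid\la x,x\ra=-1\}$. The following facts are in
\cite{Mess,Notes,BSe}.

A spacetime $M\in\GH$ is the quotient of a convex open set
$\tilde M\subset\AdS$ by a representation $\rho:\Gamma\to SO_0(V)$. Under
$SO_0(V)/\pm1\simeq PSL_2(\R)^2$ this is a pair $(\rho_l,\rho_r)$ of Fuchsian
representations, which identifies $\GH$ with $\T\times\T$. In particular
$T_M\GH=H^1(\Gamma,\so(V))$ has dimension $2N$.

The null lines of $V$ form a quadric $\R P^1\times\R P^1$. The limit set
$\Lambda\simeq\partial\Gamma$ is the graph, in this quadric, of the
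homeomorphism conjugating $\rho_l$ to $\rho_r$. A plane $\xi^\bot$, with
$\xi\in\Lambda$, meets $\tilde M\cup\Lambda$ only at $\xi$.

In terms of left and right earthquakes,
\begin{equation}\label{eq:mess}
\rho_l=E_l^{\lambda_+}m_+=E_r^{\lambda_-}m_-,\qquad
\rho_r=E_r^{\lambda_+}m_+=E_l^{\lambda_-}m_- .
\end{equation}
By the earthquake theorem, each of $(m_+,\lambda_+)$ and $(m_-,\lambda_-)$ is
a homeomorphism from $\GH$ to $\T\times\ML$.

We also need three results on lengths.
\begin{itemize}
\item[(a)] Along an earthquake path $t\mapsto E^{t\mu}m$, the length of
$\nu\in\ML$ is convex and $\iota(\mu,\nu)$-Lipschitz \cite{Ker}.
\item[(b)] If $\ell_h\le\ell_m$ on $\ML$, then $h=m$ \cite{Th}. If $h$ stays
in a compact subset of $\T$ and $\ell_h\le C\ell_m$ for a fixed $C$, then $m$
stays in a compact subset \cite{PT}.
\item[(c)] There is a constant $C_0$, depending only on the genus, such that
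$|\ell_{m_+}(\lambda_+)-\ell_{m_-}(\lambda_-)|\le C_0$ for all $M\in\GH$. This
is due to Bonsante, Seppi and Tamburelli \cite{BST}, who compare both lengths
with the volume of the core.
\end{itemize}

\begin{lemm}\label{lem:bound}
Let $\epsilon>0$. The set of $M\in\GH$ for which $m_+$ lies in a given compact
set and $\iota(\lambda_-,\cdot)\le(1-\epsilon)\ell_{m_+}$ is relatively
compact.
\end{lemm}

\begin{proof}
The hypothesis keeps $\lambda_-$ in a compact set. By (\ref{eq:mess}) and (a),
$$\ell_{m_-}(\lambda_-)=\ell_{\rho_l}(\lambda_-)
\le\ell_{m_+}(\lambda_-)+\iota(\lambda_+,\lambda_-)
\le\ell_{m_+}(\lambda_-)+(1-\epsilon)\ell_{m_+}(\lambda_+).$$
With (c) this gives
$\epsilon\,\ell_{m_+}(\lambda_+)\le\ell_{m_+}(\lambda_-)+C_0$. So
$(m_+,\lambda_+)$ stays in a compact set.
\end{proof}

\section{Surfaces of constant curvature}\label{sec:K}

Let $f:\tilde S\to\AdS$ be the equivariant lift of a smooth spacelike Cauchy
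surface, and $n$ its future unit normal. Set
$$I=\la df,df\ra,\qquad dn=-df\circ B,\qquad \II=I(B\,\cdot,\cdot).$$
Then $\nabla df=I\,f-\II\,n$, and $I$ has curvature $-1-\det B$. The surface
is convex towards the past if $B>0$, and towards the future if $B<0$.

Let $J=(-\pi,0)\cup(0,\pi)$. By a theorem of Barbot, B\'eguin and Zeghib
\cite{BBZ}, for each $\sigma\in J$ the spacetime $M$ contains a unique Cauchy
surface $\Sigma_\sigma$ on which $\det B=\tan^2(\sigma/2)$ and $B$ has the
sign of $\sigma$. Those with $\sigma>0$ foliate the future of the core, and
those with $\sigma<0$ foliate its past. The induced metric of $\Sigma_\sigma$
is $\cos^2(\sigma/2)$ times a hyperbolic metric, whose class we denote by
$h_\sigma\in\T$.

The two families are dual. If $\sigma<0$, the normal $n$ of $\Sigma_\sigma$
parametrizes $\Sigma_{\sigma+\pi}$, and if $\sigma>0$ then $-n$ parametrizes
$\Sigma_{\sigma-\pi}$. So the third fundamental form of a surface in one
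family is the induced metric of a surface in the other.

\begin{lemm}\label{lem:lapse}
The surface $\Sigma_\sigma$ depends smoothly on $(\sigma,M)$. For fixed $M$,
these surfaces can be parametrized so that, with a dot for $\partial_\sigma$,
\begin{equation}\label{eq:lapse}
\dot f=a\,n,\qquad \dot n=df(\nabla a)-a\,f,\qquad \dot I=-2a\,\II,
\end{equation}
where $a$ is a positive function on $S$.
\end{lemm}

\begin{proof}
Any normal variation $\dot f=a\,n$ satisfies the other two formulas in
(\ref{eq:lapse}), as well as $\dot B=-\mathrm{Hess}\,a+a(1+B^2)$. Hence the
variation of $\log\det B$ is
$$-\tr(B^{-1}\mathrm{Hess}\,a)+a\,\tr(B+B^{-1}).$$
For $\sigma>0$, the maximum principle shows that this elliptic operator is
invertible and that its inverse preserves positivity. Smoothness follows from
the implicit function theorem and the uniqueness of $\Sigma_\sigma$. Since
$\log\tan^2(\sigma/2)$ has positive derivative, $a>0$. For $\sigma<0$ both the
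operator and this derivative change sign.
\end{proof}

In particular $\ell_\sigma=\cos(\sigma/2)\ell_{h_\sigma}$ decreases on
$(0,\pi)$. More precisely, since $S$ is compact,
\begin{equation}\label{eq:strict}
0<s<s'<\pi\quad\Longrightarrow\quad \ell_{s'}\le\theta\,\ell_s
\ \text{ for some }\theta=\theta(M,s,s')<1 .
\end{equation}

\section{Infinitesimal bendings and their Gauss map}\label{sec:gauss}

Let $f$ parametrize $\tilde\Sigma_\sigma$. An infinitesimal bending of $f$ is
a smooth map $g:\tilde S\to V$ such that
$$\la f,g\ra=0,\qquad \la df(X),dg(X)\ra=0\ \text{ for all }X .$$
Give $V\oplus V$ the quadratic form $(x,y)\mapsto\la x,y\ra$, of signature
$(4,4)$, and let $Q$ be its projective quadric. The two equations, with the
derivative of the first, say that $\phi=(f:g)$ is a totally isotropic
immersion into $Q$. This is the situation of \cite{Sev}.

The maximal isotropic subspaces form two families $Q_\pm$, and each tangent
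plane of $\phi$ lies in one member $\phi_\pm$ of each family. The graphs of
the elements of $\so(V)$ form an affine chart of one family, which we call
$Q_+$. The Gauss map $\phi_+$ stays in this chart. Indeed $f$ and the image of
$df$ span the nondegenerate hyperplane $n^\bot$, so there is a unique
$\kappa:\tilde S\to\so(V)$ with
$$g=\kappa f,\qquad dg=\kappa\,df .$$

We call the bending \emph{automorphic}, with cocycle $\tau$, if
\begin{equation}\label{eq:auto}
\kappa(\gamma p)=\gamma\cdot\kappa(p)+\tau(\gamma)\qquad(\gamma\in\Gamma),
\end{equation}
where $\Gamma$ acts through $\mathrm{Ad}\,\rho$. For example, let $f_t$ be a
path of $\rho_t$-equivariant immersions whose induced metric is stationary at
$t=0$. Its derivative is an automorphic bending, with cocycle
$\dot\rho\rho^{-1}$.

Identify $\wedge^2V$ with $\so(V)$ by $(x\wedge y)z=\la y,z\ra x-\la x,z\ra y$.

\begin{defn}
Let $\cH_\sigma$ be the space of fields $\delta$ of $I$-self-adjoint
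endomorphisms of $TS$ such that
$$d^\nabla\delta=0,\qquad\tr(B^{-1}\delta)=0 .$$
The second condition says that $I(\delta\,\cdot,\cdot)$ is apolar to $\II$. We
put $\alpha_\delta=n\wedge df(\delta\,\cdot)$, an equivariant $1$-form with
values in $\so(V)$.
\end{defn}

\begin{lemm}\label{lem:gauss}
The differentials $d\kappa$ of the Gauss maps of automorphic bendings are
exactly the forms $\alpha_\delta$ with $\delta\in\cH_\sigma$. Moreover
$\det\delta<0$ wherever $\delta\neq0$.
\end{lemm}

\begin{proof}
Put $\alpha=d\kappa$. Differentiating the equations that define $\kappa$ gives
$\alpha f=0$ and $\alpha(X)df(Y)=\alpha(Y)df(X)$. By the first equation,
$\alpha=n\wedge df(\delta\,\cdot)+\beta\,e_1\wedge e_2$ for some field of
endomorphisms $\delta$ and some $1$-form $\beta$, where $(e_1,e_2)$ is an
orthonormal tangent frame. The tangential part of the second equation gives
$\beta=0$, and its normal part says that $\delta$ is self-adjoint. For
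self-adjoint $\delta$ we have
$$d\alpha_\delta(X,Y)=-\det B\,\tr(B^{-1}\delta)\,df(X)\wedge df(Y)
+n\wedge df\big(d^\nabla\delta(X,Y)\big).$$
So $\alpha_\delta$ is closed if and only if $\delta\in\cH_\sigma$. Conversely,
a primitive $\kappa$ of such a form satisfies (\ref{eq:auto}) for some cocycle,
and $g=\kappa f$ is a bending because $dg=\kappa\,df$.

Finally, $B^{-1}\delta$ is traceless and self-adjoint for the definite form
$\II$. Its determinant is therefore negative unless it vanishes, and
$\det B>0$.
\end{proof}

The de Rham class $[\alpha_\delta]\in H^1(\Gamma,\so(V))$ is the class of the
cocycle $\tau$. We set
$$L_\sigma=\{[\alpha_\delta]\mid\delta\in\cH_\sigma\}\subset T_M\GH .$$

\section{Two surfaces of opposite convexity}\label{sec:opp}

The next result is an anti-de Sitter counterpart of Schlenker's infinitesimal
rigidity theorem \cite{Sch}. Spacetimes with convex boundary are the subject
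of \cite{PSS}, and we claim no novelty for the statement. Our proof uses the
classical count of zeros of the tangential part of a bending \cite{Vekua},
carried across the limit set in the spirit of \cite{Sch,HS}.

\begin{prop}\label{prop:opp}
Let $\sigma_-<0<\sigma_+$ and $\delta_\pm\in\cH_{\sigma_\pm}$. If
$[\alpha_{\delta_+}]=[\alpha_{\delta_-}]$, then $\delta_+=\delta_-=0$.
\end{prop}

Write $\Sigma_\pm$ for the two lifted surfaces. We choose primitives of
$\alpha_{\delta_\pm}$ with the same cocycle $\tau$, and regard them as one map
$\kappa$ on $\Sigma_+\cup\Sigma_-$.

The closure of the region between the two surfaces is a convex body $K$ in an
affine chart of $P(V)$. Its boundary is
$\partial K=\Sigma_+\cup\Lambda\cup\Sigma_-$, and $\Sigma_\pm\cup\Lambda$ is
the Gromov compactification of $\Sigma_\pm$ (see \cite{Mess,BSe}). For
$y\in\partial K$, let $H_y$ be the tangent plane if $y\in\Sigma_\pm$, and
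$H_y=y^\bot$ if $y\in\Lambda$. This support plane meets $K$ only at $y$. It is
continuous in $y$, because the dual surfaces also have $\Lambda$ as their
boundary at infinity.

Consider the $2$-plane
$$\Pi_y=y\wedge H_y\subset\wedge^2V,$$
that is, the pencil of lines through $y$ in $H_y$. In the affine chart,
$Y\mapsto y\wedge Y$ identifies the direction of $H_y$ with $\Pi_y$. So $\Pi$
is the pull-back of $TS^2$ by the outer normal map of $K$, which has degree
$1$. It extends the tangent bundles of $\Sigma_\pm$ and has Euler number $2$.

Pair $\so(V)$ with $\wedge^2V$ by $\la\kappa,x\wedge y\ra=\la\kappa x,y\ra$.
On $\Sigma_\pm$ we define a section $u$ of $\Pi^*$ by
$$u(y)=\la\kappa(y),\cdot\,\ra|_{\Pi_y}.$$
Up to a positive factor, it is the $1$-form $\la g,df\ra$. A constant
$Z\in\so(V)$ defines in the same way a continuous section $u_Z$ on all of
$\partial K$.

\begin{lemm}\label{lem:cont}
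The section $u$ extends continuously to $\partial K$.
\end{lemm}

\begin{proof}
We have $\wedge^2V=W_l\oplus W_r$, the sum of the adjoint representations of
the two factors $PSL_2(\R)$. For $\xi=(\xi_l,\xi_r)\in\Lambda$, the pencil
$\Pi_\xi$ is spanned by the two rulings of the null quadric through $\xi$.
These are the null lines of $W_l$ and $W_r$ that correspond to $\xi_l$ and
$\xi_r$. Let $N_\xi=\{w\in\wedge^2V\mid w\wedge\Pi_\xi=0\}$. A line that meets
every line of the pencil $\Pi_\xi$ passes through $\xi$ or lies in $H_\xi$.
Hence
\begin{equation}\label{eq:transv}
\Pi_y\cap N_\xi=0\qquad\text{for }y\in\partial K,\ y\neq\xi .
\end{equation}

Fix a norm on $\wedge^2V$ and a word metric on $\Gamma$. The orbit maps of
$\rho_l$ and $\rho_r$ are quasi-isometries. So the Cartan decomposition in
each factor gives a constant $c>0$ with this property: if
$\gamma_k^{-1}\to\xi$ and $w_k\to w\notin N_\xi$, then
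\begin{equation}\label{eq:expand}
\liminf_{k\to\infty}e^{-c|\gamma_k|}\,|\gamma_kw_k|>0 .
\end{equation}

Fix a compact set whose translates cover $\Sigma_+\cup\Sigma_-$. For $y$ on
these surfaces, choose a geodesic $1=\gamma_0,\dots,\gamma_q$ in $\Gamma$ such
that $\gamma_q^{-1}y$ lies in that set. We claim that, with $C$ independent of
all choices,
\begin{equation}\label{eq:decay}
|\gamma_j^{-1}w|\le Ce^{-cj}|w|\qquad(w\in\Pi_y,\ 0\le j\le q).
\end{equation}
If not, there is a sequence of counterexamples with $j\to\infty$. We may
assume that $\gamma_j^{-1}\to\xi\in\Lambda$, that
$\gamma_j^{-1}y\to y'\in\partial K$, and that the unit vectors along
$\gamma_j^{-1}w$ converge to some $w'\in\Pi_{y'}$. Since $1$ lies on a
geodesic from $\gamma_j^{-1}$ to $\gamma_j^{-1}\gamma_q$, we have $y'\neq\xi$.
Then $w'\notin N_\xi$ by (\ref{eq:transv}), and (\ref{eq:expand}) gives a
contradiction.

By (\ref{eq:auto}) and the cocycle identity,
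$\kappa(y)-\tau(\gamma_j)=\sum_{i=j}^q\gamma_i\cdot v_i$ with uniformly bounded
$v_i$. So (\ref{eq:decay}) gives
$$|\la\kappa(y)-\tau(\gamma_j),w\ra|\le C'e^{-cj}|w|\qquad(w\in\Pi_y).$$
With a larger constant, this remains true when $\gamma_j$ is replaced by an
element at bounded distance from it.

Now fix a geodesic ray $(\eta_j)$ from $1$ to $\xi\in\Lambda$. Let $y_k\to\xi$
and $w_k\to w$, with $w_k\in\Pi_{y_k}$. For each $j$ and all large $k$, the
$j$-th point of the geodesic chosen for $y_k$ is at uniformly bounded distance
from $\eta_j$. Thus all limit points of $\la\kappa(y_k),w_k\ra$ lie within
$C''e^{-cj}|w|$ of $\la\tau(\eta_j),w\ra$. Letting $j\to\infty$, we see that
the sequence converges to a limit that depends only on $(\xi,w)$, linearly in
$w$. This defines the continuous extension.
\end{proof}

\begin{lemm}\label{lem:generic}
For any $b\in\R$ and almost every $Z\in\so(V)$, the section $bu+u_Z$ has no
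zero on $\Lambda$.
\end{lemm}

\begin{proof}
The dual of the bundle of null lines of $W_l$ is the tangent bundle of
$\R P^1$, and elements of $W_l$ define projective vector fields. So the
restriction of $u$ to the lines $\Pi_\xi\cap W_l$ is a continuous vector field
$X_l$ on $\R P^1$. By (\ref{eq:auto}) it satisfies
$X_l-\gamma_*X_l=\tau_l(\gamma)$, where $\tau_l$ is the left component of
$\tau$.

These equations have at most one continuous solution, because an invariant
field vanishes at the hyperbolic fixed points, which are dense. One solution
is the boundary value of an infinitesimal quasiconformal deformation
representing $\tau_l$, and this has modulus of continuity $O(t\log(1/t))$
\cite{Ahlfors}. So $X_l$ is $\frac34$-H\"older in $\xi_l$. Likewise the right
component $X_r$ is $\frac34$-H\"older in $\xi_r$.

Being the graph of a homeomorphism, $\Lambda$ has a Lipschitz parametrization.
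The $Z$ for which $bu+u_Z$ vanishes at a given point form an affine $4$-plane,
which is a $\frac34$-H\"older function of the parameter. The union of these
planes has Hausdorff dimension at most $4+\frac43<6=\dim\so(V)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:opp}]
For any bending $g$, the form $\beta=\la g,df\ra$ satisfies
$$(\nabla_X\beta)(X)=-\la g,n\ra\,\II(X,X).$$
In a coordinate $z$ conformal for $\II$, write
$\beta=\bar U\,dz+U\,d\bar z$. Then $\partial_{\bar z}U=pU+p'\bar U$ with
smooth coefficients $p,p'$. By the similarity principle \cite{Vekua}, either
$\beta$ vanishes identically on the surface, or its zeros are isolated and
have positive index. In the first case $\la g,n\ra=0$ as well, so $g=0$ and
its Gauss map is $0$.

Choose three points of $\Sigma_+$. Counting dimensions, we find a nonzero pair
$(b,Z)\in\R\oplus\so(V)$ such that $bu+u_Z$ vanishes at all three. This is the
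section associated with the Gauss map $b\kappa+Z$.

Suppose that it does not vanish identically on $\Sigma_+$. Its three zeros are
then isolated, with total index at least $3$. By Lemma \ref{lem:generic}, an
arbitrarily small change of $Z$ removes all zeros from $\Lambda$. The new
section has finitely many zeros on $\partial K$, all of positive index. Those
near the three points still have total index at least $3$. This is impossible,
since the Euler number is $2$.

Hence $b\kappa+Z=0$ on $\Sigma_+$. This forces $b\ne0$, so $\kappa$ is
constant on $\Sigma_+$ and $\delta_+=0$. The same argument gives $\delta_-=0$.
\end{proof}

\section{The Lagrangians $L_\sigma$}\label{sec:lag}

Identify $\wedge^4V$ with $\R$ so that $f\wedge n\wedge e_1\wedge e_2=1$ for
positive orthonormal tangent frames of the surfaces $\Sigma_\sigma$. The
exterior product then becomes a nondegenerate invariant symmetric form on
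$\so(V)=\wedge^2V$. It defines the conformal structure of $Q_+$ in our affine
chart. It also defines a symplectic form on $\GH$, by Goldman's construction
\cite{Goldman}:
$$\omega([\alpha],[\alpha'])=\int_S\alpha\wedge\alpha' ,$$
where the product is taken on both the forms and their values.

\begin{prop}\label{prop:lag}
The map $\delta\mapsto[\alpha_\delta]$ is an isomorphism from $\cH_\sigma$ onto
$L_\sigma$. The space $L_\sigma$ is Lagrangian and depends smoothly on
$(\sigma,M)$. The map $h_\sigma:\GH\to\T$ is a submersion, and
$\ker dh_\sigma=L_\sigma$. If $\sigma<0<\sigma'$, then
$L_\sigma\cap L_{\sigma'}=0$.
\end{prop}

\begin{proof}
Injectivity and the last assertion follow from Proposition \ref{prop:opp}. All
the forms $\alpha_\delta$ take their values in $n\wedge V$, so
$\alpha_\delta\wedge\alpha_{\delta'}=0$ pointwise.\footnote{For bendings, this
expresses the total isotropy of $\phi_+$, which is part of the differential
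triality of \cite{Sev}.} Thus $L_\sigma$ is isotropic and
$\dim\cH_\sigma\le N$.

A symmetric form apolar to $\II$ is the real part of a quadratic differential
for the conformal structure of $\II$. On such forms $d^\nabla$ equals
$\bar\partial$ up to a bundle isomorphism and terms of order zero. By
Riemann--Roch its real index is $N$. So $\dim\cH_\sigma=N$ and the operator is
surjective. Its kernel therefore depends smoothly on the parameters.

Take a path in $\GH$ along which $h_\sigma$ is stationary at $t=0$. We can
parametrize the surfaces $\Sigma_\sigma$ so that the induced metric itself is
stationary, and the derivative is then an automorphic bending. Hence
$\ker dh_\sigma\subset L_\sigma$. Since this kernel has dimension at least
$N$, equality holds and $h_\sigma$ is a submersion.
\end{proof}

The sign in Lemma \ref{lem:gauss} now governs the motion of $L_\sigma$.

\begin{prop}\label{prop:pos}
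Fix $M$. If $\sigma\mapsto\tau_\sigma\in L_\sigma$ is smooth and nowhere zero,
then $\omega(\tau_\sigma,\dot\tau_\sigma)>0$.
\end{prop}

\begin{proof}
Write $\tau_\sigma=[\alpha]$ with $\alpha=n\wedge df(\delta\,\cdot)$, where
$\delta\in\cH_\sigma$ is smooth in $\sigma$ and the surfaces are parametrized
as in Lemma \ref{lem:lapse}. Modulo $n\wedge V$, we have
$\dot\alpha=\dot n\wedge df(\delta\,\cdot)$. Therefore
\begin{align*}
(\alpha\wedge\dot\alpha)(X,Y)
&=-2\,n\wedge\dot n\wedge df(\delta X)\wedge df(\delta Y)\\
&=-2a\,\det\delta\;f\wedge n\wedge df(X)\wedge df(Y),
\end{align*}
because only the term $-af$ of $\dot n$ contributes. It follows that
$$\omega(\tau_\sigma,\dot\tau_\sigma)=-2\int_S a\,\det\delta\;dA_I .$$
This is positive, since $a>0$ and $\det\delta<0$ wherever $\delta\ne0$.
\end{proof}

\section{Cyclic order}\label{sec:order}

We now use the standard comparison argument for positive paths of Lagrangians
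(see \cite{Arnold}). Fix $M$ and $r\in(0,\pi)$, so that
$T_M\GH=L_r\oplus L_{-\pi/2}$.

A Lagrangian transverse to $L_{-\pi/2}$ is the graph of a linear map
$A:L_r\to L_{-\pi/2}$. It is described by the symmetric form
$F(v,v')=\omega(v,Av')$ on $L_r$. Two such Lagrangians are transverse if and
only if the difference of their forms is nondegenerate. We write $F_s$ for the
form of $L_s$, so that $F_r=0$.

\begin{prop}\label{prop:order}
The form $F_s$ is defined for every $s\in J$ other than $-\pi/2$, and for
$0<s<s'<\pi$ we have
$$F_{-\pi/4}<F_s<F_{s'}<F_{-3\pi/4}.$$
\end{prop}

\begin{proof}
For $s>0$ the form $F_s$ is defined by Proposition \ref{prop:lag}. Applying
Proposition \ref{prop:pos} to $\tau_s=v+A_sv$ gives $\dot F_s(v,v)>0$ for
$v\ne0$. This proves the middle inequality.

For $t<0$, the space $L_t$ is transverse to $L_r$, so it is the graph of a map
$A'_t:L_{-\pi/2}\to L_r$. By the same computation, the form
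$\omega(w,A'_tw)$ increases strictly with $t$. It vanishes at $t=-\pi/2$, so
it is definite, with the sign of $t+\pi/2$, at all other $t$. For these $t$
the map $A'_t$ is invertible, and
$$F_t(A'_tw,A'_tw)=-\omega(w,A'_tw).$$
In particular $F_{-\pi/4}<0<F_{-3\pi/4}$. These are the outer inequalities at
the parameter $r$.

By Proposition \ref{prop:lag}, the forms $F_s-F_{-\pi/4}$ and
$F_{-3\pi/4}-F_s$ are nondegenerate for every $s\in(0,\pi)$. Since they are
positive at $s=r$, they are positive on the whole interval.
\end{proof}

\begin{cor}\label{cor:local}
For $0<\sigma<\sigma'<\pi$, the map $(h_\sigma,h_{\sigma'}):\GH\to\T\times\T$
is a local diffeomorphism.\qed
\end{cor}

The order gives more than transversality, because its bounds hold all the way
to the ends of the interval.

\begin{lemm}\label{lem:chart}
Let $M_0\in\GH$ and $0<s<s'<\pi$. There are coordinates
$(x,y)\in\R^N\times\R^N$ centred at $M_0$, and constants $C,\epsilon>0$, with
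the following property. Throughout the chart, and for every
$t\in(0,s]\cup[s',\pi)$, the space $L_t$ is the graph of a matrix $A$ with
$\|A\|\le C$ and
$$x\cdot Ax\le-\epsilon|x|^2\ \text{ if }t\le s,\qquad
x\cdot Ax\ge\epsilon|x|^2\ \text{ if }t\ge s'.$$
\end{lemm}

\begin{proof}
Take $r\in(s,s')$. Near $M_0$, choose a continuous frame of $T\GH$ adapted to
$L_r\oplus L_{-\pi/2}$, in which $\omega$ pairs the two summands by the
standard scalar product. At every point,
$$F_{-\pi/4}<F_t\le F_s<0\quad(t\le s),\qquad
0<F_{s'}\le F_t<F_{-3\pi/4}\quad(t\ge s').$$
The four bounding forms are continuous in $M$. So the required inequalities
hold in this frame on a neighbourhood of $M_0$, uniformly in $t$. Choose
coordinates whose frame agrees with ours at $M_0$. After shrinking the chart
and weakening the constants, the inequalities hold in the coordinate frame as
well.
\end{proof}

\section{Degenerations}\label{sec:degen}

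Approximating the boundary of the core by surfaces of constant curvature is a
familiar device (see \cite{BDMS,DS1}). The limits below are essentially known,
by the work of Belraouti \cite{Bel}. We derive them from the following form of
a result of Bonsante, Mondello and Schlenker
\cite[Lemma 1.9 and Theorem 1.12]{BMS}.

Let $h\in\T$ and $\lambda\in\ML\setminus\{0\}$, and choose a sign $\pm$. Let
$\theta_k>0$ tend to $0$, and let $h_k^*\in\T$ satisfy
$\theta_k\ell_{h_k^*}\to2\iota(\lambda,\cdot)$ on simple closed curves. (Such
sequences exist, by Thurston's compactification.) Then there are spacetimes
$M_k$ in which $\Sigma_{\pm\theta_k}$ has first and third fundamental forms
$\cos^2(\theta_k/2)h$ and $\sin^2(\theta_k/2)h_k^*$, and they converge to the
spacetime with $(m_\pm,\lambda_\pm)=(h,\lambda)$.

\begin{lemm}\label{lem:limit}
For $0<t<\pi$ we have $\ell_\pi\le\ell_t\le\ell_0$. For each simple closed
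curve $\gamma$, the function $\ell_t(\gamma)$ tends to $\ell_0(\gamma)$ as
$t\to0$ and to $\ell_\pi(\gamma)$ as $t\to\pi$, locally uniformly on $\GH$.
\end{lemm}

\begin{proof}
The functions involved are continuous on $\GH$, and $\ell_t$ is monotone in
$t$. By Dini's theorem it is enough to treat a fixed $M$. If $M$ is Fuchsian,
then $\ell_t=\cos(t/2)\ell_0$ and $\ell_\pi=0$. So assume that
$\lambda_\pm\ne0$.

Apply the result just quoted to $(m_+,\lambda_+)$. For fixed $t$ and large
$k$, we have
$\ell_t(M_k)\le\ell_{\theta_k}(M_k)=\cos(\theta_k/2)\,\ell_0(M)$, and hence
$\ell_t\le\ell_0$ on $M$. Now apply it to $(m_-,\lambda_-)$. By duality,
$$\ell_t(M_k)\ge\ell_{\pi-\theta_k}(M_k)=\sin(\theta_k/2)\,\ell_{h_k^*},$$
and hence $\ell_t\ge\ell_\pi$ on $M$.

The inequality $\cos(t/2)\ell_{h_t}\le\ell_{m_+}$ keeps $h_t$ in a compact set
as $t\to0$. By fact (b) of section \ref{sec:core}, every limit point is $m_+$.
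This proves the first limit.

For the second limit, consider chains $P_0,\dots,P_q=\gamma P_0$ of support
planes taken along the geodesic of $\gamma$ on the past boundary of the core.
By the definition of the bending measure \cite{BB}, the sum of the angles
between consecutive planes tends to $\iota(\lambda_-,\gamma)$ as the chain is
refined. These angles are the distances in $\AdS$ between the dual points
$P_i^*$.

The points $P_i^*$ lie on the future boundary of $\tilde M$. They are
therefore limits, as $t\to\pi$, of points $p_i\in\tilde\Sigma_t$ with
$p_q=\gamma p_0$. The intrinsic distance on $\tilde\Sigma_t$ is at most the
distance in $\AdS$: cut the surface by a timelike plane through the two
points, and apply the reverse triangle inequality. So
$\limsup_{t\to\pi}\ell_t(\gamma)$ is at most the sum of the angles. Refining
the chain gives $\limsup_{t\to\pi}\ell_t(\gamma)\le\ell_\pi(\gamma)$.
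\end{proof}

We do not differentiate $m_+$ or $\lambda_-$. Instead, we integrate the
inequalities of Lemma \ref{lem:chart} before passing to the limit.

\begin{prop}\label{prop:inj}
For $0\le\sigma<\sigma'\le\pi$, the map $(\ell_\sigma,\ell_{\sigma'})$ is
locally injective on $\GH$.
\end{prop}

\begin{proof}
Choose $\sigma<s<s'<\sigma'$, and take the chart of Lemma \ref{lem:chart} at a
given point $M_0$. Choose $R>0$ so that it contains the closed box $|x|\le R$,
$|y|\le(2C+1)R$. Let $U$ be the smaller box $|x|<R$, $|y|<R$.

Let $p\in U$ and $t\in(0,s]$. The level set of $\ell_t$ through $p$ is an
integral manifold of $L_t$, whose slope is at most $C$. It therefore contains
the graph through $p$ of a $C$-Lipschitz map $\psi_t$, defined on the whole
ball $|x|<R$. Integrating along segments gives
\begin{equation}\label{eq:minus}
(\psi_t(x)-\psi_t(x'))\cdot(x-x')\le-\epsilon|x-x'|^2 .
\end{equation}
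Let $t\to\sigma$. By the Arzel\`a--Ascoli theorem, a subsequence of the
$\psi_t$ converges to a Lipschitz map $\psi$. This map still satisfies
(\ref{eq:minus}), and its graph $G$ contains $p$. By Lemma \ref{lem:limit},
or by continuity if $\sigma>0$, the map $\ell_\sigma$ is constant on $G$.

Near any point, $\ell_\sigma$ is topologically a projection
$\R^N\times\R^N\to\R^N$. For $\sigma>0$ this holds because it is a submersion,
and for $\sigma=0$ because $(m_+,\lambda_+)$ is a homeomorphism. So its level
sets are $N$-manifolds, and $M_0$ has an open neighbourhood $W\subset U$ that
meets each level set in a connected set.

Suppose that $p\in W$, and let $E$ be the level set of $\ell_\sigma$ through
$p$. By invariance of domain, $G$ is open in $E$. It is also closed in the
cylinder $|x|<R$. Since $E\cap W$ is connected, $E\cap W\subset G$.

The same argument applies to $t\in[s',\pi)$ tending to $\sigma'$, using the
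homeomorphism $(m_-,\lambda_-)$ if $\sigma'=\pi$. It gives a neighbourhood
$W'$ of $M_0$ in which each level set of $\ell_{\sigma'}$ lies in the graph of
a map $\psi'$ satisfying
$$(\psi'(x)-\psi'(x'))\cdot(x-x')\ge\epsilon|x-x'|^2 .$$

Now let $(x,y)$ and $(x',y')$ be two points of $W\cap W'$ at which
$(\ell_\sigma,\ell_{\sigma'})$ takes the same value. They lie on a common
graph of each kind, so
$$\epsilon|x-x'|^2\le(y-y')\cdot(x-x')\le-\epsilon|x-x'|^2 .$$
Hence $x=x'$, and then $y=y'$.
\end{proof}

\section{The dominated pairs}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{th:slab}]
Write $\Psi=(\ell_\sigma,\ell_{\sigma'})$ and $\cD=\cD_{\sigma,\sigma'}$. The
projective space of $\ML$ is compact, so $\cD$ is open in the $2N$-manifold
$\cX_\sigma\times\cX_{\sigma'}$. By (\ref{eq:strict}) and Lemma
\ref{lem:limit}, the continuous map $\Psi$ takes its values in $\cD$. By
Proposition \ref{prop:inj} and invariance of domain, it is a local
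homeomorphism.

Next, $\Psi:\GH\to\cD$ is proper. Suppose that $\Psi(M)$ stays in a compact
subset of $\cD$. Then $\ell_\sigma=\cos(\sigma/2)\ell_h$ with $h$ in a compact
set, and $\ell_{\sigma'}\le(1-\epsilon)\ell_\sigma$ for a fixed $\epsilon>0$.
Since $\ell_\sigma\le\ell_{m_+}$, fact (b) of section \ref{sec:core} keeps
$m_+$ in a compact set. Moreover
$$\iota(\lambda_-,\cdot)\le\ell_{\sigma'}\le(1-\epsilon)\ell_\sigma
\le(1-\epsilon)\ell_{m_+} .$$
By Lemma \ref{lem:bound}, $M$ stays in a compact set.

Finally, $\cD$ is contractible. If $\sigma'=\pi$, scaling the lamination to
$0$ retracts $\cD$ onto a copy of $\T$. If $\sigma'<\pi$, a point of $\cD$ is
a pair $(h,h')\in\T\times\T$ with
$\cos(\sigma'/2)\ell_{h'}<\cos(\sigma/2)\ell_h$. Move $h'$ to $h$ along the
left earthquake path that joins them. By convexity of lengths the inequality
persists, so $\cD$ retracts onto the diagonal.

A proper local homeomorphism is a covering. Since $\GH$ is connected and $\cD$
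is contractible, $\Psi$ is a homeomorphism onto $\cD$.
\end{proof}

Theorem \ref{th:mixed} is the case $\sigma=0$, $\sigma'=\pi$. Through
(\ref{eq:mess}), it can be stated without any Lorentzian geometry.

\begin{cor}
Given $m\in\T$ and $\lambda\in\ML$, the equation
$$E_l^{\mu}m=E_r^{2\lambda}E_r^{\mu}m$$
has exactly one solution $\mu\in\ML$ if (\ref{eq:dom}) holds, and none
otherwise.\qed
\end{cor}

\begin{remq}
For $0<\sigma<\sigma'<\pi$, the map of Theorem \ref{th:slab} is a
diffeomorphism, by Corollary \ref{cor:local}. By duality, it prescribes the
first fundamental form of $\Sigma_\sigma$, in the future of the core, and the
third fundamental form of $\Sigma_{\sigma'-\pi}$, in its past. Thus the
theorem also solves the mixed problem for these surfaces.
\end{remq}

\end{document}
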